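\documentclass[10pt,twoside]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SpG}{\operatorname{Sp}}
\newcommand{\M}{\mathrm{M}}
\newcommand{\PC}{\mathrm{PC}}
\newcommand{\Idm}{\mathrm{I}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}

\title[Products of conjugacy classes over the integers]{Products of conjugacy classes in linear and symplectic groups over the integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For an integer matrix $A$ let $\nu(A)$ be the largest dimension of an eigenspace of $A$ modulo a prime. It is shown that there is an absolute constant $\delta>0$ such that the product of any three conjugacy classes of $\SL(n,\Z)$ with $\nu\le\delta n$ is the whole group. In particular the Deligne--Simpson equation $B_1B_2B_3=\Idm_n$ has an integral solution in these classes, and the solution can be chosen absolutely irreducible modulo every prime. Nothing is assumed about the characteristic polynomials. The same holds over all fields and all rings of $S$-integers. It follows that the product of two strictly hyperbolic classes of $\SpG(2n,\Z)$ with small $\nu$ contains every element with $\nu\le n+3$, and that the product of three is $\SpG(2n,\Z)$.
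\end{abstract}

\maketitle

\section{Introduction}

Thompson's conjecture states that every finite nonabelian simple group is the square of a conjugacy class. After the work of Ellers and Gordeev \cite{EG} and of Larsen and Tiep \cite{LT}, the remaining cases were treated by Liao, Wang and Zhang \cite{LWZ}. For the symplectic groups they use a theorem of Nielsen \cite{Ni}: if $K$ is a field and $2n\ge6$, then the product of two cyclic, strictly hyperbolic classes of $\SpG(2n,K)$ contains all nonscalar elements.

Behind these results lies a more general question. Given three conjugacy classes of matrices, are there representatives with product $\Idm_n$? It has been studied in three settings.
\begin{enumerate}
\item Over $\mathbb C$, with the requirement that the triple be irreducible, it is the Deligne--Simpson problem; see Simpson \cite{Si}, Crawley-Boevey \cite{CB}, and Crawley-Boevey and Shaw \cite{CBS}.
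\item Over finite fields, large classes can be handled by character estimates \cite{LT}. For $\mathrm{PSL}(n,2)$, Sheinfeld \cite{Sh} has recently shown that $\Omega\Omega^{-1}$ contains all elements of support different from $1$ whenever $\Omega$ is large.
\item Over an arbitrary field, the product of two cyclic classes contains all nonprimary matrices of the right determinant (B\"unger and Nielsen \cite{BN}). It contains all nonscalar ones if $n\ge3$ and one class is triangularizable (Lev \cite{Lev}).
\end{enumerate}

Over $\Z$ these methods are not available. A typical characteristic polynomial is irreducible, and it belongs to many integral classes. The results we know of concern special classes, such as Levelt's hypergeometric triples \cite{BH}, or need more factors. For large $n$, every element of $\SL(n,\Z)$ is a product of $6$ commutators \cite{DV} and of $87$ values of a given nontrivial word \cite{AM}. The bounds in \cite{KLM} for powers of a conjugacy class grow with $n$. We answer the question over $\Z$ for all classes without large eigenspaces.

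Throughout, $R$ is a field or a ring of $S$-integers in a global field; the main example is $R=\Z$. A \emph{class} of $\GL(n,R)$ is an orbit under conjugation by $\SL(n,R)$. For $A\in\M(n,R)$ put
\[
\nu(A)=\max_{\mathfrak p,\lambda}\ \dim\ker(A-\lambda\Idm_n \bmod\mathfrak p),
\]
where $\mathfrak p$ runs through the prime ideals of $R$, including $0$, and $\lambda$ through an algebraic closure of the residue field. A companion matrix has $\nu=1$. Since always $\nu\ge1$, a hypothesis $\nu\le\delta n$ implies $n\ge1/\delta$.

\begin{theorem}\label{main}
There is an absolute constant $\delta>0$ with the following property. Let $\Omega_1,\Omega_2,\Omega_3$ be classes of $\GL(n,R)$ with $\nu(\Omega_i)\le\delta n$. Then every $g\in\GL(n,R)$ with $\det g=\det\Omega_1\Omega_2\Omega_3$ is a product
\[
g=B_1B_2B_3,\qquad B_i\in\Omega_i .
\]
The factors can be chosen so that $B_1$ and $B_2$ generate the $R$-algebra $\M(n,R)$.
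\end{theorem}

In particular $\Omega_1\Omega_2$ contains every matrix of the right determinant with $\nu\le\delta n$. We also obtain integral solutions of the Deligne--Simpson problem.

\begin{corollary}\label{DS}
Let $\Omega_1,\dots,\Omega_k$ be classes of $\GL(n,R)$ whose determinants have product $1$. Assume that $\nu(\Omega_i)\le\delta n$ for at least three indices $i$. Then there are $B_i\in\Omega_i$ with $B_1\cdots B_k=\Idm_n$ which act absolutely irreducibly modulo every prime.
\end{corollary}

\begin{proof}
Fix representatives of all classes but three with $\nu\le\delta n$. The product has the form $g_0Xg_1Yg_2Zg_3=X'Y'Z'g$ with $g=g_0g_1g_2g_3$, where $X',Y',Z'$ are the conjugates of $X,Y,Z$ by $g_0$, $g_0g_1$, $g_0g_1g_2$. They run through three classes with $\nu\le\delta n$. Apply Theorem \ref{main} to $g^{-1}$.
\end{proof}

For instance, let $n\ge1/\delta$, and let $f_1,f_2,f_3\in\Z[x]$ be monic of degree $n$ with $f_1(0)f_2(0)f_3(0)=(-1)^n$. Then the $f_i$ are the characteristic polynomials of three integer matrices with product $\Idm_n$.

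\begin{remark}\label{size}
The hypothesis on $\nu$ has the right order of magnitude. If $A_1$ and $A_2$ have fixed spaces of dimension $>n/2$ modulo some prime, then every element in the product of their classes has the eigenvalue $1$ modulo that prime.

The hypothesis also holds for almost all matrices. Let $f\in\F_p[x]$ be irreducible of degree $d$ and $f\ne x$. For a random $A\in\GL(n,\F_p)$, the expected number of $\F_p[x]$-embeddings $(\F_p[x]/f)^j\to\F_p^n$ is at most $1$. If there is one, there are at least $p^{dj^2}/4$. So for $j\ge2$ the proportion of $\SL(n,\F_p)$ with $\nu\ge j$ is at most $8p^{2-j^2}$. Hence the congruence conditions $\nu\le\delta n$ exclude a subset of $\SL(n,\widehat\Z)$ of measure $O(2^{-\delta^2n^2})$.
\end{remark}

We turn to the symplectic group. For a monic polynomial $q$ whose constant term is a unit, let $q^*$ be its monic reciprocal. Extending the definition in \cite{Ni}, we call a conjugacy class of $\SpG(2n,\Z)$ \emph{strictly hyperbolic} if its characteristic polynomial is $qq^*$, where $q$ and $q^*$ are comaximal in $\Z[x]$. An example is $q=(x^3-x-1)^m$.

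\begin{theorem}\label{symp}
There is an absolute constant $\delta'>0$ with the following property. Let $\Omega_1,\Omega_2,\Omega_3$ be strictly hyperbolic classes of $\SpG(2n,\Z)$ with $\nu(\Omega_i)\le\delta'n$.
\begin{enumerate}
\item $\Omega_1\Omega_2$ contains every $g\in\SpG(2n,\Z)$ with $\nu(g)\le n+3$.
\item $\Omega_1\Omega_2\Omega_3=\SpG(2n,\Z)$.
\end{enumerate}
\end{theorem}

The condition in (1) says that $g-\Idm_{2n}$ and $g+\Idm_{2n}$ have rank at least $n-3$ modulo every prime. Our constants $\delta,\delta'$ are very small, and we do not determine their best values. Nor do we decide which matrices with larger eigenspaces lie in a product of two classes.

The theorems follow from three auxiliary results. The first is the main one.

\begin{proposition}\label{three}
There is an absolute constant $\delta_0>0$ with the following property. Let $A_1,A_2,A_3\in\GL(n,R)$ with $\nu(A_i)\le\delta_0n$ and $\det A_1A_2A_3=1$. Then there are $B_i$ in the class of $A_i$ such that $B_1B_2B_3=\Idm_n$ and $B_1,B_2$ generate $\M(n,R)$.
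\end{proposition}

\begin{lemma}\label{reduce}
For every $\varepsilon>0$ there is $\eta>0$ with the following property. If $A,h\in\GL(n,R)$ and $\nu(A)\le\eta n$, then $\nu(Bh)\le\varepsilon n$ for some $B$ in the class of $A$.
\end{lemma}

As in \cite{Ni}, let $\PC(g)$ be the set of upper left $n\times n$ corners of the conjugates of $g\in\SpG(2n,\Z)$.

\begin{lemma}\label{corner}
There are absolute constants $c,n_0$ such that the following holds for $n\ge n_0$ and $g\in\SpG(2n,\Z)$.
\begin{enumerate}
\item If $\nu(g)\le n+3$, then $\PC(g)$ contains a matrix $A$ with $\nu(A)\le c$ and with prescribed determinant $\pm1$.
\item There is a symmetric $S\in\M(n,\Z)$ with $\nu\left(g\left(\begin{smallmatrix}\Idm_n&S\\0&\Idm_n\end{smallmatrix}\right)\right)\le n+3$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\eta$ belong to $\varepsilon=\delta_0$ in Lemma \ref{reduce}, and put $\delta=\min(\delta_0,\eta)$. Choose $B_3\in\Omega_3$ with $\nu(B_3g^{-1})\le\delta_0n$. Apply Proposition \ref{three} to $\Omega_1$, $\Omega_2$ and $B_3g^{-1}$, and conjugate the solution so that its third member is $B_3g^{-1}$.
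\end{proof}

\begin{proof}[Proof of Theorem \ref{symp}]
Let $P$ be symplectic with characteristic polynomial $qq^*$ as above. Then $\Z^{2n}=\ker q(P)\oplus\ker q^*(P)$. The adjoint $q(P^{-1})$ of $q(P)$ is invertible on $\ker q(P)$, so this summand is Lagrangian, and likewise the other. Hence $P$ is conjugate to $A\oplus A^+$, where $A$ is a matrix of $P$ on $\ker q(P)$ and $A^+$ is its inverse transpose. So $\Omega_i$ contains some $A_i\oplus A_i^+$ with $\nu(A_i)\le\delta'n$. It also contains every block triangular symplectic matrix whose upper left corner is similar to $A_i$.

Put $\delta'=\min(\delta/c,1/n_0)$, where we assume $c\ge1$. Then $n\ge n_0$ and $c\le\delta n$.

(1) We use the factorization from \cite{Ni}. By Lemma \ref{corner}(1) we may assume that $g=\left(\begin{smallmatrix}A&B\\C&D\end{smallmatrix}\right)$ with $\nu(A)\le c$ and $\det A=\det A_1A_2$. By Theorem \ref{main}, $A=B_1B_2$ with $B_i$ similar to $A_i$. Then
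\[
g=\begin{pmatrix}B_1&0\\CB_2^{-1}&B_1^+\end{pmatrix}
\begin{pmatrix}B_2&B_1^{-1}B\\0&B_2^+\end{pmatrix}\in\Omega_1\Omega_2 .
\]

(2) Apply Lemma \ref{corner}(2) to $g(A_3\oplus A_3^+)^{-1}$. We obtain $P\in\Omega_3$ with $\nu(gP^{-1})\le n+3$, and $gP^{-1}\in\Omega_1\Omega_2$ by (1).
\end{proof}

The proof of Proposition \ref{three} has two steps. In Section \ref{sec-normal} we show that a matrix with small $\nu$ is similar to a permutation matrix altered only in a small principal submatrix. In Section \ref{sec-three} we start from three such permutation matrices with product $\Idm_n$ and cancel each alteration by conjugating the other two matrices. The second step adapts the displacement trick of Dennis and Vaserstein \cite{DV}; see also \cite{BIP}. The only arithmetic input for Theorem \ref{main} is bounded elementary generation.

\section{Preliminaries}

\subsection{Notations}
Matrices act on columns, and $[x,y]=xyx^{-1}y^{-1}$. A family of vectors is written as a row, so that it can be multiplied by a matrix on the right. Let $X$ index the standard basis of $R^n$. For $E\subseteq X$, let $\GL(E)$ and $\SL(E)$ be the subgroups of $\GL(n,R)$ and $\SL(n,R)$ whose elements agree with $\Idm_n$ outside $E\times E$. We say that these elements are \emph{supported} on $E$.

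Let $V$ be a free $R$-module of finite rank. We use two consequences of Steinitz's theorem. A family that is linearly independent modulo every prime is part of a basis of $V$. If $j<\rank V$, then any $j$ vectors lie in the span of $j+1$ members of some basis.

If $V$ is generated by $j$ elements as an $R[A]$-module, then $\nu(A)\le j$. Over each residue field, $\dim\ker f(A)\le\nu(A)\deg f$ for every polynomial $f\ne0$.

\subsection{Commutators}

\begin{proposition}\label{width}
There is an absolute constant $N$ such that for all $m\ge3$ every element of $\SL(m,R)$ is a product of $N$ commutators in $\SL(m,R)$.
\end{proposition}

\begin{proof}
This combines known results. Every element of $\SL(3,R)$ is a product of an absolutely bounded number of elementary matrices. For fields this is Gaussian elimination, for $\Z$ it is due to Carter and Keller \cite{CK}, and the uniform statement is \cite[Theorem A]{KPV}. The group $\SL(m,R)$ is generated by elementary matrices \cite{BMS}. So by Tavgen's rank reduction (\cite{Ta}; see the section of \cite{KPV} on this theorem), each of its elements is a product of a number of unitriangular matrices bounded independently of $m$ and $R$. A unitriangular matrix of size $m\ge3$ is a product of two commutators \cite{DV}.
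\end{proof}

\subsection{Chains}
Over fields, the next lemma is a known fact about locally linearly dependent operators; see \cite{BS}.

\begin{lemma}\label{generic}
Let $T_1,\dots,T_d\colon V\to V'$ be linear maps of free $R$-modules. Assume that over each residue field every nontrivial linear combination of the $T_i$ has rank at least $2d$. Then there is $v\in V$ such that $T_1v,\dots,T_dv$ are independent modulo every prime.
\end{lemma}

\begin{proof}
Over a field, rank at least $d$ suffices. If the field has $q$ elements, the kernels of the $q^d-1$ nontrivial combinations do not cover $V$. If it is infinite, choose $v$ so that $U=\langle T_1v,\dots,T_dv\rangle$ has maximal dimension. Suppose that $Tv=0$ for a nontrivial combination $T$. Let $w\in V$, and let the $T_iv$ with $i\in I$ be a basis of $U$. By maximality, the vectors $T_i(v+\tau w)$, $i\in I$, and $Tw$ are dependent for all $\tau\ne0$, and therefore also for $\tau=0$. So $Tw\in U$ and $\rank T<d$, a contradiction.

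Now let $R$ not be a field, and let $F$ be its field of fractions. Call $v$ good at $\mathfrak p$ if the $T_iv$ are independent modulo $\mathfrak p$. Choose $v_0$ good at $0$. It is good outside a finite set $\Sigma_0$ of maximal ideals. The field case, applied modulo the span of the $T_iv_0$, gives $z\in V$ such that the $2d$ vectors $T_iv_0,T_iz$ are independent over $F$.

By the Chinese remainder theorem there is $v_1$ good at all members of $\Sigma_0$. Add to it $\tau z$, where $\tau$ lies in all members of $\Sigma_0$. For all but finitely many such $\tau$, the $2d$ vectors $T_iv_0,T_iv_1$ become independent over $F$. They are then independent outside a finite set $\Sigma\supseteq\Sigma_0$ of maximal ideals. Choose $a\equiv0$ at $\Sigma_0$ and $a\equiv1$ at $\Sigma\setminus\Sigma_0$. Then $av_0+(1-a)v_1$ is good at every prime.
\end{proof}

A \emph{chain} of length $d$ for $A$ is a sequence $v,Av,\dots,A^{d-1}v$.

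\begin{lemma}\label{chains}
Let $A\in\GL(n,R)$, and let $d_1,\dots,d_k\le d$ be positive integers with $\sum d_i\le n-d(\nu(A)+2)$. Then there are chains of lengths $d_1,\dots,d_k$ which together are part of a basis of $R^n$.
\end{lemma}

\begin{proof}
Let $Y$ be the span of the first $i-1$ chains. Over each residue field, a nonzero polynomial of degree $<d$ in $A$, followed by the projection to $R^n/Y$, has rank at least $n-\rank Y-d\nu(A)\ge2d$. Apply Lemma \ref{generic} to the maps $R^n\to R^n/Y$ induced by $A^j$, $0\le j<d_i$.
\end{proof}

\section{A normal form}\label{sec-normal}

Let $\alpha\in\GL(n,R)$ be a monomial matrix. We also write $\alpha$ for its permutation of $X$. Let $E\subseteq X$ meet every cycle of $\alpha$. The \emph{height} of $x\in E$ is the least $h\ge1$ with $\alpha^hx\in E$, and $\{x,\alpha x,\dots,\alpha^{h-1}x\}$ is the \emph{tower} over $x$. The towers partition $X$. Those of height at least $2$ are called \emph{tall}.

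\begin{lemma}\label{normal}
For each $s\ge2$ there is $\delta_1(s)>0$ with the following property. Assume that there are $K$ towers of height $1$ and $K$ tall towers, all of height at most $s$. Then the class of every $A\in\GL(n,R)$ with $\nu(A)\le\delta_1(s)n$ contains a matrix $e\alpha$ with $e\in\GL(E)$.
\end{lemma}

In a companion matrix the coefficients fill a whole column. The idea of the proof is to rearrange them into a small rectangle, as in the baby-step giant-step evaluation of polynomials \cite{PS}.

\begin{proof}
Put $d=4s^2+s$ and $\delta_1(s)=1/(6d(s+1))$. Since $n\le(s+1)K$, we have $K\ge6d\nu(A)$. Divide the tall towers into $k=\lceil K/4s\rceil$ nonempty groups of at most $4s$ towers. To each group assign the sum of its heights plus $s$. These $k$ numbers are at most $d$, and their sum is $n-(K-ks)$, where
\[
K-ks\ge\tfrac34K-s\ge\tfrac12K\ge d(\nu(A)+2).
\]
By Lemma \ref{chains} there are chains of these lengths, starting at $v_1,\dots,v_k$, and a family $y$ of $K-ks$ vectors which completes them to a basis. Cut each chain into \emph{tall segments}, whose lengths are the heights in its group, followed by a \emph{final segment} of length $s$. Let $u$ be the family of the $k$ first vectors of the final segments.

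\emph{Step 1.} Write $Ay=yD+w$, where $D$ is a matrix and $w$ is a family in the span of the chains. Suppose that $w$ involves only chain vectors $A^jv_i$ with $j\le m$, where $m\ge1$. Then $w=w_0+Aw'$, where $w_0$ lies in $\langle v_1,\dots,v_k\rangle$ and $w'$ involves only $j\le m-1$. We have
\[
A(y-w')=(y-w')D+(w'D+w_0).
\]
So replacing $y$ by $y-w'$ lowers $m$. Hence we may assume that $Ay$ lies in the span of $y$ and $v_1,\dots,v_k$.

\emph{Step 2.} Expanding $A^su$ in the basis gives
\[
A^su=z_0+Az_1+\dots+A^{s-1}z_{s-1}+yD',
\]
where $z_j$ is a family in the span of the first vectors of the segments of length $>j$. Define
\[
u_0=u,\qquad u_{j+1}=Au_j-z_{s-1-j}\quad(0\le j\le s-2).
\]
Then $u_j=A^ju-\sum_{i=1}^jA^{j-i}z_{s-i}$, and therefore $Au_{s-1}=z_0+yD'$. The difference $u_j-A^ju$ lies in the span of the tall segments and of $u,\dots,A^{j-1}u$. So we still have a basis if we replace each $A^ju$ by $u_j$.

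\emph{Step 3.} Let $W$ be the span of $y$, of $u_0,\dots,u_{s-1}$, and of the first vectors of the tall segments. Then $A$ maps $y$, the $u_j$, and the last vector of each tall segment into $W$. Index the tall segments by the corresponding tall towers, and the $K$ vectors in $y,u_0,\dots,u_{s-1}$ by the towers of height $1$. Thus $W$ is spanned by the basis vectors indexed by $E$.

Rescale the vectors of the tall segments by units to match the entries of $\alpha$. Rescale one vector of $y$ so that the base change has determinant $1$. Let $A'$ be the matrix of $A$ in the new basis. Column $x$ of $A'$ equals column $x$ of $\alpha$ if $\alpha x\notin E$, and it lies in $R^E$ if $\alpha x\in E$. Hence $A'\alpha^{-1}\in\GL(E)$.
\end{proof}

\section{Three classes with product one: Proof of \ref{three}}\label{sec-three}

\subsection{Cells}
Let $N$ be as in Proposition \ref{width}. Let $Q$ be an integer which is large in terms of $N$, and put $l=4Q(Q+1)-1$. Let
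\[
\delta_0=\min\bigl(\delta_1(l+1),\,1/(l(l+2))\bigr).
\]
Then $n\ge l(l+2)$, so there is a permutation $\sigma$ of $X$ all of whose cycles have length $l$ or $l+2$. Let $K$ be the number of cycles, and let $X_0$ contain one point from each. We regard $\sigma$ as a matrix; its determinant is $1$. Put
\[
\alpha_1=\sigma,\qquad\alpha_2=\sigma^Q,\qquad\alpha_3=\sigma^{-Q-1}.
\]
These matrices commute and have product $\Idm_n$. Each has the same orbits as $\sigma$, because $l$ and $l+2$ are prime to $Q(Q+1)$.

The sets $X_m=\sigma^mX_0$ with $0\le m<l$ are pairwise disjoint. We call $X_{i+Qj}$ the \emph{cell} with coordinates $(i,j)$. The matrices $\alpha_1,\alpha_2,\alpha_3$ move the cells by $(1,0)$, $(0,1)$, $(-1,-1)$, and any two of these vectors form a basis of $\Z^2$. Distances between cells refer to the maximum norm.

The configuration of cells used below depends only on $N$. We take $Q$ so large that it fits, with a margin, into the square $0\le i,j<Q$. So different coordinates always give disjoint cells.

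\subsection{Products of two commutators}

\begin{lemma}\label{line}
Let $H$ be a subgroup and $\alpha$ an element of a group. Write $h^{(i)}=\alpha^ih\alpha^{-i}$, and assume that $H^{(0)},\dots,H^{(m)}$ commute with each other. If $h_i\in H$ and $h_m\cdots h_1h_0=1$, then
\[
\prod_{i=0}^mh_i^{(i)}=[x,\alpha],\qquad\text{where }x=\prod_{i=0}^{m-1}(h_i\cdots h_0)^{(i)}.
\]
\end{lemma}

\begin{proof}
Put $x_i=h_i\cdots h_0$ and $x_{-1}=1$. The $i$-th component of $[x,\alpha]$ is $x_ix_{i-1}^{-1}=h_i$.
\end{proof}

\begin{lemma}\label{patch}
Let $\alpha,\beta,\gamma$ be $\alpha_1,\alpha_2,\alpha_3$ in some order. Let $C$ be a cell and $E=C\cup\gamma C$. Then every $e\in\SL(E)$ has the form $[x,\alpha][y,\beta]$, where $x$ and $y$ have determinant $1$ and are supported on cells whose distance from $C$ is bounded in terms of $N$.
\end{lemma}

\begin{proof}
Let $H=\SL(E)$, and let $h^{(i,j)}$ be the conjugate of $h\in H$ by $\alpha^i\beta^j$. As $\gamma=(\alpha\beta)^{-1}$, two different copies $H^{(i,j)}$ have disjoint supports unless their indices differ by $\pm(1,1)$. So the copies with $j$ even commute with each other, and so do those with $i$ even.

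Since $|E|=2K\ge3$, we can write $e^{-1}=c_N\cdots c_1$ with $c_j=t_j^{-1}s_j^{-1}t_js_j$ and $s_j,t_j\in H$. Let $f$ be the element of $\prod H^{(i,j)}$ with the following components for $1\le j\le N$, and with all other components trivial.
\[
\begin{array}{c|ccc}
&\text{column }0&\text{column }2&\text{column }4\\ \hline
\text{row }4j-2&s_j^{-1}t_j^{-1}&s_j&t_j\\
\text{row }4j&s_jt_j&s_j^{-1}&t_j^{-1}
\end{array}
\]
Here rows run in the direction of $\alpha$ and columns in the direction of $\beta$. In each row the ordered product of Lemma \ref{line} is $1$. Hence $f=[x,\alpha]$.

Now consider $f^{-1}e$, where $e$ occupies the place $(0,0)$. The ordered products of its columns $2$ and $4$ are $1$. That of column $0$ is $c_N\cdots c_1e=1$. Hence $f^{-1}e=[y,\beta]$. Both $x$ and $y$ are products of conjugates of elements of $H$.
\end{proof}

\subsection{The solution}
Call $(s_1,s_2,s_3)$ a \emph{local solution} if $s_1\alpha_1s_2\alpha_2s_3\alpha_3=\Idm_n$, that is,
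\begin{equation}\label{local}
s_1\cdot\alpha_1s_2\alpha_1^{-1}\cdot\alpha_3^{-1}s_3\alpha_3=\Idm_n .
\end{equation}
This condition is invariant under simultaneous cyclic permutation of the $s_i$ and the $\alpha_i$. By \eqref{local}, the componentwise product of local solutions is a local solution if their supports have distance at least $5$ from each other. We construct five local solutions in five regions with this spacing. The fifth region is placed in higher rows of the square than the other four.

\emph{Determinants.} Fix a point $x_0$ in the first region. Let $d_1,d_2,d_3$ be the diagonal matrices with the entry $\det A_1$, $\det A_2$, $\det A_3$ at $x_0$, $\alpha_1^{-1}x_0$, $\alpha_3x_0$ respectively, and with all other diagonal entries $1$. Then $(d_1,d_2,d_3)$ is a local solution.

\emph{The three classes.} For $i=1,2,3$ choose a cell $C_i$ in a region of its own, and put $E_i=C_i\cup\alpha_iC_i$. For the monomial matrix $d_i\alpha_i$, the points of $C_i$ have height $1$, and those of $\alpha_iC_i$ have height $l-1$ or $l+1$. By Lemma \ref{normal}, the class of $A_i$ contains a matrix $e_id_i\alpha_i$ with $e_i\in\GL(E_i)$. Comparing determinants gives $e_i\in\SL(E_i)$.

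By Lemma \ref{patch}, $e_1^{-1}=[x,\alpha_2][y,\alpha_3]$. Thus
\[
\bigl(e_1,\ [\alpha_1^{-1}x\alpha_1,\alpha_2],\ [\alpha_3y\alpha_3^{-1},\alpha_3]\bigr)
\]
is a local solution. Cyclic permutation gives a local solution with second component $e_2$ and one with third component $e_3$. In each of them the other two components have the form $[\,\cdot\,,\alpha_j]$.

\emph{The fifth solution.} This one serves only to generate $\M(n,R)$. Let $M_0$ be the number of cells at distance at most $1$ from the first four regions. Let $J$ be a union of $M=2M_0+3$ cells whose coordinates are congruent to each other modulo $4\Z^2$. Let $w\in\GL(J)$; it will be specified below. Write $w^{(i,j)}$ for the conjugate of $w$ by $\alpha_2^i\alpha_3^j$. The copies of $\GL(J)$ with $0\le i,j\le3$ have disjoint supports. Put
\[
f=w^{(0,0)}\,(w^{-1})^{(2,0)}\,(w^{-1})^{(0,2)}\,w^{(2,2)} .
\]
By Lemma \ref{line}, $f=[x,\alpha_2]$ and $f^{-1}=[y,\alpha_3]$, and the formula there shows that $\det x=\det y=1$. So $(\Idm_n,\ \alpha_1^{-1}f\alpha_1,\ \alpha_3f^{-1}\alpha_3^{-1})$ is a local solution whose second and third components have the form $[\,\cdot\,,\alpha_2]$ and $[\,\cdot\,,\alpha_3]$.

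Let $(s_1,s_2,s_3)$ be the product of the five local solutions, and put $B_i=s_i\alpha_i$. Then $B_1B_2B_3=\Idm_n$. Let $y_i$ be the product of the first arguments of the commutators $[\,\cdot\,,\alpha_i]$ occurring in $s_i$. It has determinant $1$, and its support is disjoint from $E_i$ and from the support of $d_i$. So
\begin{equation}\label{conj}
B_i=e_id_i[y_i,\alpha_i]\alpha_i=y_i(e_id_i\alpha_i)y_i^{-1}.
\end{equation}
Hence $B_i$ lies in the class of $A_i$.

\subsection{Irreducibility}
Let $\Lambda$ be the $R$-algebra generated by $B_1$ and $B_2$. It contains their inverses, and therefore
\[
t=[B_1,B_2]=s_1\cdot\alpha_1s_2\alpha_1^{-1}\cdot\alpha_2s_1^{-1}\alpha_2^{-1}\cdot s_2^{-1}.
\]
We have $t=t_0t_1$, where $t_0$ is supported on the $M_0$ cells above and does not depend on $w$, and $t_1=f\alpha_1^{-1}f^{-1}\alpha_1$. So $t_1$ consists of eight copies of $w^{\pm1}$ on disjoint translates of $J$. Let $S$ be the union of these translates.

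Let $\chi$ be $x-1$ times the characteristic polynomial of $t_0$ on its $M_0$ cells. Its degree is $M_0K+1$. Choose $j\ge1$ so that $\varphi=1+x^j\chi\chi^*$ has degree $MK$. Let $w$ be the companion matrix of $\varphi$, the basis of $R^J$ being ordered cell by cell. Both $\varphi$ and $\varphi^*$ are comaximal with $\chi$. Now $\varphi\varphi^*$ annihilates $t$ on $R^S$, and $\chi$ annihilates $t$ on $R^{X\setminus S}$. So the coordinate projection $P$ onto $R^S$ is a polynomial in $t$, and $P\in\Lambda$.

Let $P_m$ be the coordinate projection onto $R^{X_m}$. Let $m_1$ and $m_2$ be the least and the greatest $m$ with $X_m\subseteq S$. The matrix $s_1$ is supported in the first four regions, which lie in lower rows. So $B_1$ shifts the rows and columns in the cells $X_m$, $m_1\le m<l$, exactly as $\sigma$ does. As $m_2<Q^2$ and $l>2Q^2$, we obtain
\[
P_{m_2}=P\cdot B_1^{m_2-m_1}PB_1^{m_1-m_2}\in\Lambda .
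\]
Multiplying by powers of $B_1$ shows that $\sigma^{m-m'}P_{m'}\in\Lambda$ whenever $m_1\le m,m'\le Q^2$.

Put $C=X_{Q^2}$. Every $K\times K$ block of $w$ is a block of $t$, so its translate to $C\times C$ lies in $\Lambda$. The first diagonal block of $w$ is a nilpotent Jordan block, and the block below it is the matrix unit with entry $1$ at $(1,K)$. These two matrices generate $\M(K,R)$. Hence $\End(R^C)\subseteq\Lambda$.

Let $i=1$ or $2$. The cell $C$ meets every tall tower over $E_i$, and these towers cover $X\setminus C_i$. Within each tall tower, $e_id_i\alpha_i$ shifts both the basis vectors and the coordinate forms, up to units. The matrix $y_i$ is supported outside $C\cup C_i$. So \eqref{conj} gives $\Lambda R^C\supseteq R^{X\setminus C_i}$. Since $C_1\cap C_2=\emptyset$, we have $\Lambda R^C=R^n$. In the same way, the coordinate forms of $C$ generate the dual of $R^n$ as a right $\Lambda$-module. Therefore
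\[
\Lambda\supseteq\Lambda\End(R^C)\Lambda=\M(n,R).
\]
This proves Proposition \ref{three}. \qed

\section{Proof of lemma \ref{reduce}}

We first put $h^{-1}$ into band form. Let $U_0=0$, and let $U_1$ be spanned by a basis vector. Suppose that $h^{-1}U_{j-1}\subseteq U_j$ and that $U_j/U_{j-1}$ is free of rank $j$. Then the image of $h^{-1}U_j$ in $R^n/U_j$ is generated by $j$ elements. So we can choose a free direct summand $U_{j+1}\supseteq U_j+h^{-1}U_j$ of rank $\rank U_j+j+1$, or else $U_{j+1}=R^n$ with a smaller increase of rank. The process reaches $R^n$ after at most $\sqrt{2n}+1$ steps.

Take a basis $e_1,\dots,e_n$ adapted to this flag, and put $F_i=\langle e_1,\dots,e_i\rangle$, with $F_i=R^n$ for $i>n$. Then $h^{-1}F_i\subseteq F_{i+\beta}$ for all $i$, with an integer $\beta\le6\sqrt n$.

Let $d=\lceil3/\varepsilon\rceil$ and $k=\lfloor n/d\rfloor-\nu(A)-2$. Then
\[
k\le\varepsilon n/3,\qquad 0<n-dk\le d(\nu(A)+3).
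\]
If $\eta$ is small enough, then $k>\beta$ and $n-dk\le\varepsilon n/2$. By Lemma \ref{chains}, $A$ has $k$ chains of length $d$ which are part of a basis. So there is a conjugate $B$ of $A$ with $Be_i=e_{i+k}$ for $i\le(d-1)k$. By rescaling the last basis vector we can make the conjugating matrix have determinant $1$.

Let $U$ be the $R[Bh]$-submodule generated by $F_k$. If $F_j\subseteq U$ and $k\le j<dk$, then
\[
e_{j+1}=Bh\,(h^{-1}e_{j+1-k})\in Bh\,F_j\subseteq U .
\]
Hence $F_{dk}\subseteq U$. So $R^n$ is generated by $k+n-dk\le\varepsilon n$ elements over $R[Bh]$. \qed

\section{Principal corners of an integral symplectic class: Proof of \ref{corner}}

Let $V=\Z^{2n}$ with the symplectic form $\omega$. Lagrangians are understood to be direct summands. Let $L$ and $L'$ be complementary Lagrangians, and let $\pi$ be the projection onto $L$ along $L'$. Then the matrices of $\pi g|_L$ lie in $\PC(g)$, and they are invertible if $L'$ is also complementary to $gL$.

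\subsection{General position}
We use the following form of the geometric sieve.

\begin{proposition}\label{sieve}
Let $Z$ be a closed subscheme of affine $m$-space over $\Z$ with $|Z(\F_p)|\le p^{m-2}$ for all primes $p$. Then some point of $\Z^m$ lies outside $Z$ modulo every $p$.
\end{proposition}

Indeed, $Z_{\mathbb Q}$ has codimension at least $2$ by the Lang--Weil estimate. So by Ekedahl's theorem \cite{Ek} these points have density $\prod_p(1-p^{-m}|Z(\F_p)|)>0$.

Let $S$ be a uniformly random symmetric $n\times n$ matrix over $\F_p$. For $x\ne0$ the vector $Sx$ takes each value with probability $p^{-n}$. For independent $x,x'$ the pair $(Sx,Sx')$ takes each value with probability at most $p^{1-2n}$.

\begin{proof}[Proof of \ref{corner}(2)]
An eigenvalue of a symplectic matrix whose eigenspace has dimension $>n$ is $\pm1$. Fix $\lambda=\pm1$, and count the vectors $(x,y)$ over $\F_p$ with $g(x+Sy,y)=\lambda(x,y)$. At most $p^n$ of them have $y=0$. Each vector with $y\ne0$ is a solution with probability at most $p^{-n}$. So the expected number of solutions is at most $2p^n$. By Markov's inequality, one of the two eigenspaces has dimension $\ge n+4$ with probability at most $4p^{-4}\le p^{-2}$. This is a closed condition on $S$, so Proposition \ref{sieve} applies.
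\end{proof}

\begin{lemma}\label{lagr}
If $\nu(g)\le n+3$, then there is a Lagrangian $L$ such that the reductions of $L$ and $gL$ modulo each prime meet in dimension at most $6$.
\end{lemma}

\begin{proof}
Let $L_S=\{(x,Sx)\}$. We count the nonzero $v=(x,y)$ over $\F_p$ such that $v$ and $gv=(x',y')$ both lie in $L_S$. Necessarily $x\ne0$. The vectors with $x,x'$ independent contribute at most $p^{2n}p^{1-2n}=p$ to the expected number. If $x'=\lambda x$, then $gv=\lambda v$. There are at most $(p-1)p^{n+3}$ eigenvectors, and they contribute at most $(p-1)p^3$.

So the expected size of $L_S\cap g^{-1}L_S$ is at most $1+p+(p-1)p^3\le p^4$. Its dimension is $\ge7$ with probability at most $p^{-3}$. Apply Proposition \ref{sieve}.
\end{proof}

\subsection{Common complements}
The next lemma uses the Sturm sequences of Barge and Lannes \cite{BL}.

\begin{lemma}\label{sturm}
There is an absolute constant $m$ with the following property. Let $L_0,L_0'$ be Lagrangians of a symplectic lattice $V_0$ of rank $12$. Let $U_1,W_1$ be complementary Lagrangians of a symplectic lattice $V_1$ of rank $12(m-1)$. Then $L_0\oplus U_1$ and $L_0'\oplus W_1$ have a common Lagrangian complement in $V_0\perp V_1$.
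\end{lemma}

\begin{proof}
For a symmetric $S\in\M(6,\Z)$ let $E(S)=\left(\begin{smallmatrix}S&-\Idm\\\Idm&0\end{smallmatrix}\right)$. Then
\[
E(S)E(0)=-\begin{pmatrix}\Idm&S\\0&\Idm\end{pmatrix},\qquad
E(0)E(S)=-\begin{pmatrix}\Idm&0\\-S&\Idm\end{pmatrix}.
\]
By the commutator relations, each elementary root element of $\SpG(12,\Z)$ is a product of at most five block unitriangular matrices of these two kinds. The group is boundedly generated by root elements \cite{Ta}. So for a fixed $m$, each of its elements has the form $\pm E(S_1)\cdots E(S_m)$.

Use symplectic coordinates $x_i,y_i\in\Z^6$, $1\le i\le m$. Here $(y_1,x_1)$ are the coordinates of $V_0$, with $L_0=\{x_1=0\}$, and in $V_1$ we have $U_1=\{x=0\}$ and $W_1=\{y=0\}$. Choose the $S_i$ so that $L_0''=E(S_1)\cdots E(S_m)L_0$ is complementary to $L_0'$. Define $L'$ by the equations
\[
y_i=S_ix_i-x_{i-1}-x_{i+1}\qquad(1\le i\le m,\ x_0=x_{m+1}=0).
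\]
It is the graph of a symmetric matrix, and so it is a Lagrangian complement of $L_0\oplus U_1$.

Given $x_m$ and $y_2,\dots,y_m$, the equations determine $x_{m-1},\dots,x_1,y_1$ in turn. So $(y_2,\dots,y_m)$ maps $L'$ onto $V_1/W_1$. On the kernel, $x_m$ is arbitrary and
\[
\binom{y_1}{x_1}=E(S_1)\cdots E(S_m)\binom{x_m}{0}.
\]
Hence the kernel projects isomorphically onto $L_0''$. Therefore $L'\to V_0/L_0'\oplus V_1/W_1$ is an isomorphism.
\end{proof}

\subsection{The corner}

\begin{proof}[Proof of \ref{corner}(1)]
Let $n\ge n_0=6m+8$, and take $L$ as in Lemma \ref{lagr}. The pairing $\omega\colon L\times gL\to\Z$ has corank at most $6$ modulo every prime. So the first $n-6$ entries of its Smith normal form are $1$. The corresponding basis vectors span $n-6$ orthogonal hyperbolic planes, and the remaining ones lie in their orthogonal complement $V_0$. We group the planes so that
\begin{gather*}
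V=V_0\perp V_1\perp V_2\perp V_3,\qquad V_i=U_i\oplus W_i\quad(i\ge1),\\
L=L_0\oplus U_1\oplus U_2\oplus U_3,\qquad gL=L_0'\oplus W_1\oplus W_2\oplus W_3 .
\end{gather*}
Here $V_0$ and $V_1$ are as in Lemma \ref{sturm}, $1\le\rank U_2\le4$, and $r=\rank U_3$ is divisible by $4$.

For $w\in W_3$ let $hw$ be the $U_3$-component of $g^{-1}w\in L$. Choose a basis $w_1,\dots,w_r$ of $W_3$ with $\omega(hw_i,w_j)=0$ for $j>i+1$. To do so, for $i=1,2,\dots$ in turn change $w_{i+1},\dots,w_r$ unimodularly so that the linear form $\omega(hw_i,\cdot)$ vanishes on $w_{i+2},\dots,w_r$. In the dual basis $u_1,\dots,u_r$ of $U_3$ we then have
\[
hw_i\in\langle u_1,\dots,u_{i+1}\rangle .
\]
Define $S\colon W_3\to U_3$ by $Sw_i=u_{i-2}+u_{i+2}$, omitting terms whose index is out of range. Its matrix is the adjacency matrix of two paths, each with an even number of vertices. So it is symmetric and unimodular.

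Let $L'$ be the sum of the following three Lagrangians: the common complement in $V_0\perp V_1$ given by Lemma \ref{sturm}; the module $\{w-Dw : w\in W_2\}$, where $D\colon W_2\to U_2$ is diagonal with entries $\pm1$ in dual bases; and $\{w-Sw : w\in W_3\}$. Then $L'$ is complementary to both $L$ and $gL$. So the corner $A=\pi g|_L$ is invertible. On $W_2$ and $W_3$ the projection $\pi$ equals $D$ and $S$. Changing one sign in $D$ changes the sign of $\det A$, so we can prescribe $\det A$.

Let $Y$ be the $\Z[A]$-submodule of $L$ generated by $L_0$, $U_1$, $U_2$, $u_1$ and $u_2$. If $u_1,\dots,u_{i+1}\in Y$ and $i+2\le r$, then $g^{-1}w_i\in Y$. Hence $Sw_i=Ag^{-1}w_i\in Y$, and so $u_{i+2}\in Y$. Thus $Y=L$, and $\nu(A)\le c:=6m+6$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AM} N. Avni and C. Meiri, Words have bounded width in $\SL(n,\Z)$, \emph{Compos. Math.} 155 (2019), 1245--1258.

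\bibitem{BL} J. Barge and J. Lannes, \emph{Suites de Sturm, indice de Maslov et p\'eriodicit\'e de Bott}, Progr. Math. 267, Birkh\"auser, 2008.

\bibitem{BMS} H. Bass, J. Milnor and J.-P. Serre, Solution of the congruence subgroup problem for $\SL_n$ ($n\ge3$) and $\SpG_{2n}$ ($n\ge2$), \emph{Publ. Math. IH\'ES} 33 (1967), 59--137.

\bibitem{BH} F. Beukers and G. Heckman, Monodromy for the hypergeometric function ${}_nF_{n-1}$, \emph{Invent. Math.} 95 (1989), 325--354.

\bibitem{BS} M. Bre\v sar and P. \v Semrl, On locally linearly dependent operators and derivations, \emph{Trans. Amer. Math. Soc.} 351 (1999), 1257--1275.

\bibitem{BN} F. B\"unger and K. Nielsen, A matrix-decomposition theorem for $\GL_n(K)$, \emph{Linear Algebra Appl.} 298 (1999), 39--50.

\bibitem{BIP} D. Burago, S. Ivanov and L. Polterovich, Conjugation-invariant norms on groups of geometric origin, \emph{Adv. Stud. Pure Math.} 52 (2008), 221--250.

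\bibitem{CK} D. Carter and G. Keller, Bounded elementary generation of $\SL_n(\mathcal O)$, \emph{Amer. J. Math.} 105 (1983), 673--687.

\bibitem{CB} W. Crawley-Boevey, Indecomposable parabolic bundles and the existence of matrices in prescribed conjugacy class closures with product equal to the identity, \emph{Publ. Math. IH\'ES} 100 (2004), 171--207.

\bibitem{CBS} W. Crawley-Boevey and P. Shaw, Multiplicative preprojective algebras, middle convolution and the Deligne--Simpson problem, \emph{Adv. Math.} 201 (2006), 180--208.

\bibitem{DV} R. K. Dennis and L. N. Vaserstein, On a question of M. Newman on the number of commutators, \emph{J. Algebra} 118 (1988), 150--161.

\bibitem{Ek} T. Ekedahl, An infinite version of the Chinese remainder theorem, \emph{Comment. Math. Univ. St. Paul.} 40 (1991), 53--59.

\bibitem{EG} E. W. Ellers and N. Gordeev, On the conjectures of J. Thompson and O. Ore, \emph{Trans. Amer. Math. Soc.} 350 (1998), 3657--3671.

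\bibitem{KLM} J. K\c edra, A. Libman and B. Martin, Strong and uniform boundedness of groups, \emph{J. Topol. Anal.} 15 (2023).

\bibitem{KPV} B. Kunyavski\u\i, E. Plotkin and N. Vavilov, Uniform bounded elementary generation of Chevalley groups, arXiv:2307.15756.

\bibitem{LT} M. Larsen and P. H. Tiep, Uniform character bounds for finite classical groups, arXiv:2403.09046; Character estimates for finite classical groups and the asymptotic Thompson conjecture, arXiv:2403.09047.

\bibitem{Lev} A. Lev, Products of cyclic similarity classes in the groups $\GL_n(F)$, \emph{Linear Algebra Appl.} 202 (1994), 235--266.

\bibitem{LWZ} J. Liao, L. Wang and J. Zhang, Thompson's conjecture for finite simple groups of Lie type over small fields, arXiv:2608.17891.

\bibitem{Ni} K. Nielsen, Products of strictly hyperbolic conjugacy classes in symplectic groups, arXiv preprint, September 2025.

\bibitem{PS} M. S. Paterson and L. J. Stockmeyer, On the number of nonscalar multiplications necessary to evaluate polynomials, \emph{SIAM J. Comput.} 2 (1973), 60--66.

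\bibitem{Sh} O. Sheinfeld, On Shalev's quantitative version of Thompson's conjecture, arXiv:2609.22004.

\bibitem{Si} C. T. Simpson, Products of matrices, in \emph{Differential geometry, global analysis, and topology}, CMS Conf. Proc. 12 (1991), 157--185.

\bibitem{Ta} O. I. Tavgen, Bounded generation of Chevalley groups over rings of algebraic $S$-integers, \emph{Math. USSR Izv.} 36 (1991), 101--128.

\end{thebibliography}

\end{document}
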